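\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\OO}{\mathcal O}
\newcommand{\A}{\mathcal A}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathbf P}
\newcommand{\F}{\mathbf F}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\codim}{\operatorname{codim}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\begin{document}

\title{Uniformization of orbicurves\\ with non-reduced stabilizers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
\noindent{\bf Abstract.} Let $\X$ be a smooth proper algebraic stack of dimension one, with finite stabilizers and generically a scheme, over an algebraically closed field of characteristic $p>0$. The stabilizers need be neither reduced nor linearly reductive. We determine exactly when $\X$ is the quotient of a projective curve by a finite group scheme. For infinitesimal stabilizers, the only obstruction is a representable morphism from the teardrop $\PP(1,p)$.

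\medskip
\noindent{\bf R\'esum\'e.} Soit $\X$ un champ alg\'ebrique propre et lisse de dimension un, \`a stabilisateurs finis et g\'en\'eriquement triviaux, sur un corps alg\'ebriquement clos de caract\'eristique $p>0$. Nous d\'eterminons quand $\X$ est le quotient d'une courbe projective par un sch\'ema en groupes fini. Pour des stabilisateurs infinit\'esimaux, la seule obstruction est un morphisme repr\'esentable de source $\PP(1,p)$.
\end{quote}

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$. An \emph{orbicurve} is a connected algebraic stack $\X$ of dimension one, smooth and proper over $k$, which has finite diagonal and contains a dense open subscheme. Its coarse space $X$ is a smooth projective curve, of genus $g$. The stabilizer $G_x$ of a point $x$ is a finite group scheme, and the set $S$ of points with $G_x\neq1$ is finite.

We call $\X$ \emph{uniformizable} if $\X\simeq[Z/G]$ for a scheme $Z$ and a finite $k$-group scheme $G$. Equivalently, there is a representable morphism $\X\to BG$. The scheme $Z$ is finite over $X$, so it is a projective curve, possibly singular or non-reduced.

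Over the complex numbers, Fenchel's conjecture, proved by Bundgaard--Nielsen and Fox (\cite{BuN}, \cite{Fo}), says that all orbicurves are uniformizable, except the line with one stacky point or with two of different orders. In characteristic $p$, a stabilizer can be non-reduced, and it no longer determines the stack even locally.

\medskip
\noindent{\bf Example.} Let $n\geq1$ and let $\X_n$ be the quotient of $\PP^1$ by the height one groupoid of vector fields vanishing to order $n$ at $\infty$. Near $\infty$, with local parameter $s$, this groupoid is $s\mapsto s+s^n\eta$, $\eta^p=0$. The orbicurve $\X_1$ is the teardrop $\PP(1,p)$, which is not uniformizable. The orbicurve $\X_2$ is $[\PP^1/\alpha_p]$. The orbicurve $\X_{p+1}$ also has stabilizer $\alpha_p$, but is not even locally a quotient by $\alpha_p$ (Remark \ref{remex}). We shall see that it is nevertheless uniformizable.

\medskip
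One is thus led to Fenchel's problem for finite group schemes: which orbicurves are uniformizable? The answer involves two numbers.

The first depends on the \'etale parts of the stabilizers. Let $K_x$ be the completion of $k(X)$ at $x$. The stack $\X$ determines a Galois extension $L_x/K_x$ with group $G_x(k)$ (see \S\ref{red}). If $e_x$ is its degree and $d_x$ the exponent of its different, we put
\begin{equation}\label{chi}
\chi=2-2g-\sum_x\frac{d_x}{e_x}.
\end{equation}

The second is defined when all the $G_x$ are infinitesimal. Let $C\to X$ be the smallest purely inseparable cover by a smooth curve that lifts to $\X$. If $S\neq\emptyset$, the Lie algebroid of the groupoid $C\times_\X C$ is $T_C(-\Delta)$ for an effective divisor $\Delta$ (see \S\ref{groupoid}), and we put $\delta(\X)=\deg\Delta$. If $S=\emptyset$, we put $\delta(\X)=0$. In the example, $\delta(\X_n)=n$.

\begin{theo}\label{main}
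Let $\X$ be an orbicurve over $k$.

\textup{a.} If $\chi\leq0$, then $\X$ is uniformizable.

\textup{b.} If $\chi>0$, then $\X$ is uniformizable if and only if both of the following hold:

\qquad\textup{i.} the $L_x/K_x$ are the local extensions of a Galois cover $\PP^1\to X$;

\qquad\textup{ii.} the normalization $\Y$ of $\X$ in this cover, which is an orbicurve with infinitesimal stabilizers, satisfies $\delta(\Y)\neq1$.
\end{theo}

Section 2 splits this statement into an ``infinitesimal'' theorem and an ``\'etale'' theorem. The first, which accounts for the non-reduced stabilizers, is proved in Section 3 by means of vector bundles. The second is proved in Section 4 by means of automorphic forms. Section 5 contains consequences, the comparison with earlier work, and some questions.

\section{From finite to infinitesimal}\label{red}

Put $\X_x=\X\times_X\Spec\widehat\OO_{X,x}$. Its reduced closed fibre is $BG_x$. By Grothendieck's existence theorem for proper stacks (\cite{Ol}, Theorem 1.4), finite \'etale covers of $\X_x$ correspond to those of $BG_x$, that is, to finite $G_x(k)$-sets. The universal cover of $\X_x$ is regular and connected, and its stabilizer is the identity component $G_x^0$. Its generic fibre defines the extension $L_x/K_x$.

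A \emph{ramification datum} on $X$ is a family of finite Galois extensions $L_x/K_x$, almost all trivial. Formula \eqref{chi} defines its invariant $\chi$. A connected Galois cover $Y\to X$ \emph{realizes} the datum if, for every $x$, its completions above $x$ are isomorphic to $L_x$. We shall prove the following two statements (see Propositions \ref{tear}, \ref{genus0}, \ref{genus1} for the first, and \ref{flat}, \ref{hyp} for the second).

\begin{theo}\label{thinf}
An orbicurve $\X$ with infinitesimal stabilizers is uniformizable, unless $g=0$ and $\delta(\X)=1$. In that case it receives a representable morphism from $\PP(1,p)$ and is not uniformizable.
\end{theo}

\begin{theo}\label{thet}
Every ramification datum with $\chi\leq0$ is realized.
\end{theo}

\begin{lem}\label{wreath}
Let $\Y\to\X$ be a finite \'etale Galois cover of orbicurves, with group $\Gamma$. Then $\X$ is uniformizable if and only if $\Y$ is.
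\end{lem}

\begin{proof}
If $\X\to BG$ is representable, so is $\Y\to BG$. Conversely, let $Z\to\Y$ be a $G$-torsor with $Z$ a scheme. The fibre product over $\Y$ of the $\gamma^*Z$, $\gamma\in\Gamma$, is a torsor over $\X$ under $G^\Gamma\rtimes\Gamma$. It is finite over $Z$, hence a scheme.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $Y\to X$ realizes the datum of $\X$, with group $\Gamma$, and let $\Y$ be the normalization of $\X$ in $k(Y)$. Over $\X_x$ it is a disjoint union of copies of the universal cover. So $\Y\to\X$ is \'etale and Galois, and $\Y$ is an orbicurve with infinitesimal stabilizers and coarse space $Y$. By Riemann--Hurwitz, $2-2g(Y)=|\Gamma|\chi$.

If $\chi\leq0$, such a cover exists by Theorem \ref{thet}, and $g(Y)\geq1$. Theorem \ref{thinf} and Lemma \ref{wreath} give (a).

Let $\chi>0$. If $\X\to BG$ is representable, each $G_x(k)\to G(k)$ is injective. A component of the associated $G/G^0$-torsor then realizes the datum, and it has genus $0$. So (i) is necessary. When (i) holds, Theorem \ref{thinf} and Lemma \ref{wreath} show that (ii) is necessary and sufficient.
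\end{proof}

\section{Infinitesimal study}

In this section the stabilizers of $\X$ are infinitesimal. We write $K=k(X)$. For a power $q$ of $p$, let $X_q$ be the smooth projective $k$-curve with function field $K^{1/q}$.

\subsection{The Frobenius groupoid}\label{groupoid}

\begin{lem}
For large $q$, the morphism $X_q\to X$ lifts to $f:X_q\to\X$. A lift is unique up to unique isomorphism, and is finite and flat of degree $q$.
\end{lem}

\begin{proof}
There is a finite surjection $Z\to\X$ from a scheme (\cite{EHKV}, Theorem 2.7), which we may take to be a smooth connected curve. The morphism $Z\times_\X Z\to Z\times_XZ$ is finite, and its geometric fibres are torsors under infinitesimal groups. It is therefore a universal homeomorphism, and induces an isomorphism of perfections. The same holds for triple products.

Hence $Z^{\rm perf}\to\X$ carries a descent datum relative to $Z^{\rm perf}\to X^{\rm perf}$. The latter morphism is faithfully flat, because the local rings of $X^{\rm perf}$ are valuation rings. A stack with finite diagonal satisfies fpqc descent (\cite{LMB}, 10.7). We obtain $X^{\rm perf}=\varprojlim X_q\to\X$, which factors through some $X_q$.

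The scheme of isomorphisms between two lifts is finite over the normal curve $X_q$ and has a unique generic section, whence uniqueness. Finally, a finite surjection between regular stacks of the same dimension is flat.
\end{proof}

Fix such a lift $f:C=X_q\to\X$ with $q>1$. Put $R=C\times_\X C$, so that $\X=[C/R]$, and $\A=p_{1*}\OO_R=f^*f_*\OO_C$. Let $s$ be a separating element of $K'=k(C)$. Then $\A$ is a locally free $\OO_C$-algebra with generic fibre
$$K'\otimes_KK'=K'[\epsilon]/(\epsilon^q),\qquad \epsilon=1\otimes s-s\otimes1 .$$
Put $\A^i=\A\cap(\epsilon^i)$ and $\LL_i=\A^i/\A^{i+1}$. For $0\leq i<q$, $\LL_i$ is a line bundle. The ideal $\A^1$ defines the identity section, so $\LL_0=\OO_C$. It contains $1\otimes u-u\otimes1$ for every local section $u$ of $\OO_C$. Therefore
$$\LL_1=\omega_C(\Delta)$$
for an effective divisor $\Delta$. When $S\neq\emptyset$ and $q$ is minimal, this is the divisor of the introduction.

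For a line bundle $M$ on $C$, the ideals $\A^i$ induce on $f^*f_*M=p_{1*}p_2^*M$ a filtration with quotients $M\otimes\LL_i$. If $\X=X$, then $\LL_i=\omega_C^{\otimes i}$.

\begin{lem}\label{height1}
The lattice $\A/\A^p$ in $K'[\epsilon]/(\epsilon^p)$ depends only on $C$ and $\Delta$.
\end{lem}

\begin{proof}
By adjunction, the local sections of $\A^\vee$ are the local endomorphisms of $f_*\OO_C$. So $\A^\vee$ is a sheaf of subrings of $\mathrm{End}_K(K')$. Its subsheaf $(\A/\A^{i+1})^\vee$ consists of those sections that are differential operators of order at most $i$. In particular $(\A/\A^2)^\vee=\OO_C\oplus T_C(-\Delta)$.

Let $\partial$ be a local generator of $T_C(-\Delta)$, and choose $\eta\in\A^1$ with $\langle\partial,\eta\rangle=1$. Then $\langle\partial^i,\eta^j\rangle$ is $0$ for $j>i$ and $i!$ for $j=i$. Thus $1,\partial,\dots,\partial^{p-1}$ is a local basis of $(\A/\A^p)^\vee$.
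\end{proof}

\subsection{A criterion}

Call a vector bundle on $\X$ \emph{faithful} if each $G_x$ acts on its fibre with trivial scheme-theoretic kernel. The bundle $f_*\OO_C$ is faithful, since its fibre at $x$ is the ring of functions on the finite scheme $C\times_\X\Spec k$, on which $G_x$ acts freely. So is $f_*M$ for any line bundle $M$, being isomorphic to $f_*\OO_C$ locally on $X$.

\begin{lem}\label{crit}
If $E$ is faithful and $f^*E$ is trivial, then $\X$ is uniformizable.
\end{lem}

\begin{proof}
In a basis of $f^*E$, the descent datum is a cocycle $c:R\to\GL_N$, equal to $1$ on the identity section. The entries of $c-1$ lie in $\A^1$, so their $q$-th powers vanish. Hence $c$ takes values in a Frobenius kernel $G$ of $\GL_N$. The resulting morphism $\X\to BG$ is injective on stabilizers, hence representable. The total space of the torsor is an algebraic space finite over $X$, hence a scheme.
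\end{proof}

From now on $S\neq\emptyset$ and $q$ is minimal. Then $q>1$, since a finite flat morphism of degree one is an isomorphism.

\subsection{Case $g=0$, $\delta=1$}

\begin{prop}\label{tear}
One always has $\delta(\X)\geq1$. If $g=0$ and $\delta(\X)=1$, there is a representable morphism $\PP(1,p)\to\X$, and $\X$ is not uniformizable.
\end{prop}

\begin{proof}
Suppose that $\Delta$ is zero or a single point. Let $\mathcal T$ be $X_{q/p}$ in the first case, and its $p$-th root stack at the image of that point in the second. There is a cover $C\to\mathcal T$ of degree $p$, with groupoid $R'$. Its divisor is again $\Delta$: at the stacky point, for a local parameter $s$, the algebra of $R'$ is generated by the root of unity $s^{-1}\otimes s=1+\epsilon/s$.

By Lemma \ref{height1}, $R'=\Spec\A/\A^p$. The closed immersion $R'\to R$ respects the groupoid laws generically, hence everywhere by flatness. It gives a representable morphism $\mathcal T\to\X$ over $X$. If $\Delta=0$, this contradicts the minimality of $q$. If $g=0$ and $\delta(\X)=1$, then $\mathcal T=\PP(1,p)$.

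It remains to see that no morphism $\PP(1,p)\to BG$, with $G$ finite, is representable. Let $\mathcal B$ be the algebra of the $G$-torsor. Reflexive graded modules over a polynomial ring in two variables are free, so $\mathcal B=\bigoplus\OO(a_i)$. Comparing extreme degrees in $\mathcal B\otimes\mathcal B\simeq\mathcal B^{\oplus|G|}$ shows that all $a_i$ vanish. So $\mu_p$ acts trivially on the fibre of $\mathcal B$, which is the regular representation of $G$. Hence $\mu_p\to G$ is trivial.
\end{proof}

\subsection{Case $g=0$, $\delta\geq2$}

Here $C\simeq\PP^1$. Put $B=f_*\OO(-1)$ and $E_0=f_*\OO(1)$. By the projection formula, $f^*E$ is trivial if and only if $E\otimes B$ has no cohomology. We shall obtain such an $E$ by modifying a sum of copies of $E_0$ outside $S$.

Let $\ell_i=\deg\LL_i$. Multiplication gives non-zero maps $\LL_1\otimes\LL_i\to\LL_{i+1}$ for $i+1<q$, and $\ell_1=\delta-2\geq0$. Therefore
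$$0=\ell_0\leq\ell_1\leq\dots\leq\ell_{q-1}.$$
The bundle $(f^*B)(1)$ is filtered with quotients $\LL_i$. So $E_0\otimes B=f_*((f^*B)(1))$ has no higher cohomology, and $V=H^0(\X,E_0\otimes B)$ has dimension $v=\sum_i(\ell_i+1)$.

\begin{lem}\label{stab}
For every subbundle $B'\subset B$ of rank $\rho$, one has $h^0(E_0\otimes B')\leq\rho v/q$. In case of equality, $(f^*B')(1)$ is globally generated.
\end{lem}

\begin{proof}
Give $(f^*B')(1)$ the induced filtration, and let $\Sigma$ be the set of the $\rho$ indices for which the quotient is non-zero. Identify the generic fibre of $B'$ with a $K$-subspace $P\subset K'$. Then $\Sigma$ is the set of $\epsilon$-adic orders of the non-zero elements of $K'\otimes_KP$.

This space is stable under $D^{(j)}\otimes1$ for $j<q$, where $D^{(j)}$ is the Hasse derivative with respect to $s$. This operator sends an element with leading term $a\epsilon^i$ to $(-1)^j\binom ija\epsilon^{i-j}$ plus terms of higher order. By Lucas' theorem, $\Sigma$ is stable under lowering a digit in base $p$.

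On the other hand, $\ell_i$ is a non-decreasing function of each digit of $i$. Chebyshev's sum inequality, applied to one digit at a time, shows that the mean of $\ell_i$ over $\Sigma$ is at most its mean over $\{0,\dots,q-1\}$. Thus
$$h^0(E_0\otimes B')=h^0((f^*B')(1))\leq\sum_{i\in\Sigma}(\ell_i+1)\leq\rho v/q .$$
If equality holds, the quotient of index $i\in\Sigma$ is all of $\LL_i$. Then $(f^*B')(1)$ is an iterated extension of line bundles of non-negative degree on $\PP^1$, so it is globally generated.
\end{proof}

We use the following fact from invariant theory, valid in every characteristic (\cite{Ki}, \cite{DW}; see \cite{AK}, \S6). Let $H\otimes V\to W$ be a linear map, where $H,V,W$ are non-zero and finite-dimensional. Suppose that
\begin{equation}\label{king}
\dim(HV')\cdot\dim V\geq\dim V'\cdot\dim W\quad\text{for all }V'\subset V.
\end{equation}
Then for some $a,b>0$ there is an element of $H\otimes\mathrm{Hom}(k^a,k^b)$ for which the induced map $V^a\to W^b$ is bijective.

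\begin{prop}\label{genus0}
If $g=0$ and $\delta(\X)\geq2$, then $\X$ is uniformizable.
\end{prop}

\begin{proof}
Choose $m$ distinct points $y$ of $X-S$. In terms of fibres at these points, put $H=\bigoplus_yE_0|_y^\vee$ and $W=\bigoplus_yB|_y$. Evaluation and contraction give $H\otimes V\to W$, and $\dim W=mq$.

\medskip
\noindent{\sc Verification of \eqref{king}.} Let $V'\subset V$. Let $B'$ be the saturation of the image of $\alpha:V'\otimes E_0^\vee\to B$, and let $\rho$ be its rank. Then $V'\subset H^0(E_0\otimes B')$, and $\dim HV'$ is the sum of the ranks of $\alpha$ at the points $y$. After splitting $f^*E_0$ and $f^*B$, the map $f^*\alpha$ is a matrix of binary forms of bounded degree. So its rank is less than $\rho$ at no more than $c$ points, where $c$ is independent of $V'$. Take $m>qvc$.

If $q\dim V'\leq\rho v-1$, then
$$v\dim HV'\geq v\rho(m-c)\geq m(\rho v-1)\geq mq\dim V'.$$
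Otherwise Lemma \ref{stab} shows that $q\dim V'=\rho v$ and that $V'$ generates $(f^*B')(1)$. Evaluation at the point of $C$ above $y$ is contraction with a linear form on $E_0|_y$. So $HV'=\bigoplus_yB'|_y$, and \eqref{king} is an equality.

\medskip
\noindent{\sc Construction of the bundle.} We obtain linear maps $(E_0|_y)^a\to k^b$ which induce a bijection $V^a\to W^b$. In particular they are surjective. Define a vector bundle $E$ by
$$0\to E\to E_0^{\,a}\to\bigoplus_yk(y)^b\to0 .$$
Tensoring with $B$ shows that $E\otimes B$ has no cohomology, so $f^*E$ is trivial. Near $S$ the bundle $E$ equals $E_0^{\,a}$, so it is faithful. Lemma \ref{crit} applies.
\end{proof}

\subsection{Case $g\geq1$}

\begin{prop}\label{genus1}
If $g\geq1$, then $\X$ is uniformizable.
\end{prop}

\begin{proof}
By Lemma \ref{wreath}, we may pull everything back along \'etale Galois covers of $X$. Write $F:C\to X$ for the projection. Saturating a flag in the generic fibre of $f_*\OO_C$ gives a filtration of this faithful bundle whose quotients are line bundles $M_1,\dots,M_q$ on $\X$. We first find bundles $W_i$ on $X$, of a common rank $r$, such that each $f^*M_i\otimes F^*W_i$ is an iterated extension of copies of $\OO_C$.

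If $g=1$, take $W_i=F_*f^*M_i^{-1}$. It has the required property by \S\ref{groupoid}, since $\omega_C$ is trivial.

If $g\geq2$, some cyclic \'etale cover of $X$ has positive $p$-rank (\cite{Ra}, 4.3.1), and hence has a cyclic \'etale cover of degree $q$. After these two pullbacks, $q$ divides each $\deg f^*M_i$. Since $F$ has degree $q$ and $F^*$ is an isogeny of Jacobians, $f^*M_i^{-1}=F^*W_i$ for a line bundle $W_i$.

Now trivialize all the $W_i$ on a neighbourhood $X'$ of $S$, and split the filtration of $f_*\OO_C$ over the affine curve $X-S$. These choices glue $(f_*\OO_C)^r$ over $X'$ to $\bigoplus M_i\otimes W_i$ over $X-S$. The result is a faithful bundle $E$, filtered with quotients $M_i\otimes W_i$. So $f^*E$ is an iterated extension of copies of $\OO_C$.

On a smooth projective curve, $H^1(\OO)$ is spanned by the classes of \'etale $\mathbf Z/p$-covers and by classes killed by a power of Frobenius. Moreover, \'etale covers of any $X_{q'}$ come from $X$. Therefore, after a further \'etale Galois cover of $X$ and an increase of $q$, the bundle $f^*E$ becomes trivial. Lemma \ref{crit} applies.
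\end{proof}

Propositions \ref{tear}, \ref{genus0} and \ref{genus1} together give Theorem \ref{thinf}.

\section{\'Etale study}

In this section $(L_x)$ is a ramification datum on $X$, with groups $\Gamma_x$ and support $S$. We may assume that $S\neq\emptyset$. Recall the theorem of Harbater and Katz--Gabber (\cite{Ka}, 1.4.1): any finite Galois extension of $k((1/t))$ is the local extension at $\infty$ of a cover of $\PP^1$ with the same group, \'etale outside $\{0,\infty\}$ and tame at $0$. For a $p$-group this cover is \'etale at $0$.

\subsection{Case $\chi=0$}

\begin{prop}\label{flat}
A ramification datum with $\chi=0$ is realized.
\end{prop}

\begin{proof}
Here $g=0$ and $\sum d_x/e_x=2$. At a wild point $d_x\geq e_x$. So either there are two wild points, both with $d_x=e_x$, or there is at most one. In both cases every $d_x/e_x$ has denominator prime to $p$. Write $\Gamma_x=P_x\rtimes\mathbf Z/m_x$, with $P_x$ the wild inertia group. Transitivity of the different, applied to the fixed field of $\mathbf Z/m_x$, gives $d_x\equiv-1\bmod m_x$. So the denominator of $d_x/e_x$ is exactly $m_x$.

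Let $m$ be the least common multiple of the $m_x$, and choose a coordinate $t$ with $\infty\notin S$. Let $Y$ be a component of the normalization of $y^m=\prod_{x\in S}(t-x)^{md_x/e_x}$. It is \'etale outside $S$ and has ramification index $m_x$ above $x$. The fields $L_x$ define on $Y$ a datum with $\chi=0$ whose groups are $p$-groups.

Either this datum is trivial, or $Y\simeq\PP^1$ and it is realized by a compositum of Katz--Gabber covers, one for each point. The Galois closure over $X$ of the resulting cover realizes $(L_x)$, because each $L_x/K_x$ is Galois.
\end{proof}

\subsection{Conductors of twists}

Until the end of \S\ref{test}, $K$ is a local field of characteristic $p$, with ring of integers $\OO$, valuation $v$, residue field $\F_Q$ and inertia group $I$. Let $L/K$ be a totally ramified Galois extension, with group $\Gamma$ of order $e$ and different exponent $d$. Let $\tau_j$ be the irreducible complex representations of $\Gamma$, and put $n_j=\dim\tau_j$. In the upper numbering, the Artin conductor is
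$$a(\eta)=\codim\eta^I+\int_0^\infty\codim\eta^{I^u}\,du ,$$
and the regular representation of $\Gamma$ has conductor $d$.

\begin{lem}\label{cond}
Let $\sigma$ be a smooth representation of $I$ of dimension $i>0$. For some $j$,
$$\dim(\tau_j\otimes\sigma)^I\leq in_j/e\qquad\text{and}\qquad a(\tau_j\otimes\sigma)\geq in_jd/e .$$
\end{lem}

\begin{proof}
For a non-zero representation $\tau$ of $\Gamma$, put
$$\theta_u(\tau)=\frac{|\Gamma^u|\,\dim(\tau\otimes\sigma)^{I^u}}{i\dim\tau}.$$
It suffices to find an irreducible $\tau$ with $\theta_u(\tau)\leq1$ for all $u\geq0$.

Let $\tau$ be irreducible, let $u'\leq u$, and put $\tau^+=\tau\otimes\mathbf C[\Gamma/\Gamma^u]$. As a representation of $I^{u'}$, $\mathbf C[\Gamma/\Gamma^u]$ is a sum of $[\Gamma:\Gamma^{u'}]$ copies of the representation induced from the trivial character of an open subgroup containing $I^u$. Frobenius reciprocity gives $\theta_{u'}(\tau^+)\leq\theta_u(\tau)$. So some irreducible constituent $\tau'$ of $\tau^+$ has $\theta_{u'}(\tau')\leq\theta_u(\tau)$. By Clifford's theorem, the characters of $\tau'$ and $\tau$ are proportional on $\Gamma^u$. Hence $\theta_w(\tau')=\theta_w(\tau)$ for all $w\geq u$.

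For large $u$ we have $\theta_u=1$. The image of $I^u$ in $\Gamma\times\GL(\sigma)$ takes only finitely many values, and descending induction through them finishes the proof.
\end{proof}

\subsection{Whittaker functions}\label{whit}

We recall the facts that we need. Let $N$ be a multiple of $2e$, let $G=\GL_N(K)$, and let $U$ be the upper unipotent subgroup. Embed $G_i=\GL_i(K)$ in the upper left corner, and put $U_i=U\cap G_i$. Fix an additive character $\psi$ of conductor $\OO$, and put $\psi(u)=\psi(\sum u_{a,a+1})$. A \emph{Whittaker function} is a function $W$ on $G$, right invariant under an open subgroup, with $W(ug)=\psi(u)W(g)$ for $u\in U$.

\medskip
\noindent{\sc Howe vectors} (see \cite{Ba}). For $m\geq1$, let $J_m$ be the group of matrices $1+x$ with $v(x_{ab})\geq m+2m(a-b)$. The formula defining $\psi$ gives a character $\psi_m$ of $J_m$. One has $J_m=J_m^+J_m^-$, where the groups $J_m^+=J_m\cap U$ increase to $U$ and the lower triangular parts $J_m^-$ decrease to $1$.

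A \emph{Howe vector of level $m$} is a Whittaker function which transforms by $\psi_m$ under right translation by $J_m$. If $W$ is fixed by $J_m^-$, its average $W^{[m]}$ over $J_m^+$ against $\psi^{-1}$ is such a vector, and $W^{[m]}(1)=W(1)$.

For a Howe vector $W$ of level $m$ and $i<N$,
\begin{equation}\label{howe}
W|_{G_i}\ \text{is supported on}\ U_i\,(J_m^-\cap G_i).
\end{equation}
Indeed, suppose that $W(h)\neq0$. Equivariance under column $i+1$ of $J_m^+$ shows that the last row of $h$ is that of an element of $J_m^-\cap G_i$, and one concludes by induction on $i$. Thus $W|_{G_i}$ is determined by $W(1)$.

On the Whittaker model of an irreducible unitary generic representation, the formula
$$\langle W,W'\rangle=\int_{U_{N-1}\backslash G_{N-1}}W\,\overline{W'}$$
defines a $G$-invariant inner product (Bernstein, \cite{Be}). By \eqref{howe}, a Howe vector of level $m$ in such a model is determined by $W(1)$, and its norm depends only on $m$ and $|W(1)|$.

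\medskip
\noindent{\sc The functional equation.} Let $1\leq i<N$. Let $Y_i$ be the normal subgroup of $U$ whose off-diagonal entries are confined to rows $\leq i$ and columns $\geq i+2$. The character $\psi$ is trivial on $Y_i$. For $a\in K^*$ and $h\in G_i$, put
$$w(a,h)=\begin{pmatrix}0&a1_{N-i}\\ h&0\end{pmatrix},\qquad \widehat W(h)=\int_{Y_i}W(w(1,h)y)\,dy .$$
Let $\pi$ and $\sigma$ be irreducible generic representations of $G$ and $G_i$. Take $W$ and $W'$ in their Whittaker models for $\psi$ and $\psi^{-1}$. After a change of variables, Theorem 2.7 of \cite{JPS2} reads
\begin{equation}\label{fe}
\int\widehat WW'\,|\det|^{s-1+\frac{N-i}2}=\pm\gamma(s,\pi\times\sigma,\psi)\int WW'\,|\det|^{s-\frac{N-i}2}.
\end{equation}
The integrals are over $U_i\backslash G_i$, and the sign is independent of $\pi$. The left side is a Laurent series in $Q^s$. Each of its coefficients is a finite linear combination of values of $W$, and the same combination serves for all Whittaker functions fixed by a given open subgroup (\cite{JPS2}, \S2).

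If $W$ is any Whittaker function for which this series vanishes for all $\sigma$ and $W'$, then $\widehat W=0$ (\cite{JPS1}, \S3).

\medskip
\noindent{\sc A Bernstein component.} Put $r_j=n_jN/e$. Let $T$ be the diagonal torus of the compact group $\prod_j\mathrm U(r_j)$, and let $\mu$ be the probability measure on $T$ given by Weyl's integration formula.

Regard a diagonal matrix $t_j\in\GL_{r_j}(\mathbf C)$ as an unramified representation of the Weil group. Under the local Langlands correspondence (\cite{LRS}), the representations
$$\rho_t=\bigoplus_j\tau_j\otimes t_j$$
give the cuspidal supports of one Bernstein component of $G$. The $\tau_j$ remain irreducible and distinct on $I$. So the centre of this component is the ring of Laurent polynomials symmetric in the entries of each $t_j$ (\cite{BD}). We shall use its element
$$z(t)=\prod_j\prod_{a\neq b}\bigl(1-Q^{-1}t_{j,a}/t_{j,b}\bigr),$$
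extended by zero on the other components.

For $t\in T$, the parameter $\rho_t$ corresponds to a tempered generic representation $\pi_t$, fully induced from its cuspidal support. Every other tempered representation in the component involves a segment of length at least two, so it is killed by $z$. On the family $(\pi_t)$, the Plancherel measure is a positive multiple of $z(t)^{-1}d\mu(t)$ (see \cite{AP}). Since $N/e$ is even, the central character of $\pi_t$ is
$$\omega_t(a)=\prod_j(\det t_j)^{n_jv(a)}.$$

\subsection{A test function}\label{test}

For a monomial matrix $w$, put $U_w=U\cap w^{-1}Uw$. One calls $w$ \emph{relevant} if $\psi(wuw^{-1})=\psi(u)$ on $U_w$. The relevant matrices are the block antidiagonal ones with scalar blocks (see \cite{Fr}). Those which are not scalar are therefore of the form $w(a,h)$, for some $1\leq i<N$. For relevant $w$ and a Whittaker function $\phi$ with compact support modulo $U$, put
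$$O_w(\phi)=\int_{U_w\backslash U}\phi(wu)\psi(u)^{-1}\,du .$$

\begin{prop}\label{local}
There is a Whittaker function $\phi$ such that:

\textup{i.} $\phi=z\cdot\phi'$, where $\phi'$, and hence $\phi$, has compact support modulo $U$;

\textup{ii.} for $a\in K^*$, the value $\phi(a1_N)$ is $1$ if $v(a)=0$, and $0$ otherwise;

\textup{iii.} if $w=w(a,h)$ is relevant, $h\in G_i$ and $O_w(\phi)\neq0$, then $-v(a)\geq id/e$.
\end{prop}

\begin{proof}
The restriction of $\pi_t$ to a compact subgroup is independent of $t$. So for some $m$, every $\pi_t$ contains a unique Howe vector $W_t$ of level $m$ with $W_t(1)=1$. We put
$$\phi=\int_TW_t\,d\mu(t).$$
Property (ii) follows from the formula for $\omega_t$.

\medskip
\noindent{\sc Compact support.} Extend $\psi_m$ by zero to $G$, and let $\xi=z\cdot\psi_m\in C_c^\infty(G)$, with $G$ acting by right translation. By the Plancherel formula, $\xi(g)$ is a positive multiple of $\int_T\langle\pi_t(g)W_t,W_t\rangle\,d\mu(t)$.

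Fix $g$, and take $n\geq m$ so large that $g^{-1}J_n^-g\subset\ker\psi_m$. By \eqref{howe},
$$\int_{J_n^+}\psi(u)^{-1}\langle\pi_t(ug)W_t,W_t\rangle\,du=\mathrm{vol}(J_n^+)\,\langle\pi_t(g)W_t,W_t^{[n]}\rangle=c_nW_t(g),$$
with $c_n>0$ independent of $t$ and $g$. In particular $W_t(g)$ is continuous in $t$. Integrate over $T$ and let $n$ grow. The case $g=1$ shows that $c_n$ is eventually constant. So $\phi(g)$ is a constant multiple of $\int_U\psi(u)^{-1}\xi(ug)\,du$. This integration commutes with right translations, hence with $z$. This proves (i).

\medskip
\noindent{\sc Mean value of the gamma factor.} Suppose that $\kappa=-v(a)<id/e$, and let $\sigma$ be an irreducible generic representation of $G_i$. Write $\sigma$ also for the semisimple representation of the Weil group attached to its cuspidal support. Put $a_j=a(\tau_j\otimes\sigma)$, and let $\Phi_j$ be the geometric Frobenius on $(\tau_j\otimes\sigma)^I$, a space of dimension $b_j$. Up to a monomial in $Q^s$ independent of $t$, the factor $\omega_t(a)\gamma(s,\pi_t\times\sigma,\psi)$ equals
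$$\prod_j(\det t_j)^{a_j-\kappa n_j}\,\frac{\det(1-Q^{-s}\,t_j\otimes\Phi_j)}{\det(1-Q^{s-1}\,t_j^{-1}\otimes\Phi_j^{-1})}.$$
By Lemma \ref{cond}, there is a $j$ with $a_j>\kappa n_j$ and $b_j<r_j$. For this $j$, the power of $\det t_j$ times the numerator is a combination of Schur functions $s_\lambda(t_j)$, where $\lambda$ has exactly $r_j$ non-zero parts. By Cauchy's identity, the expansion of the inverse of the denominator in powers of $Q^s$ involves only the $\overline{s_\lambda(t_j)}$ where $\lambda$ has at most $b_j$ parts. Orthogonality of the characters of $\mathrm U(r_j)$ gives, coefficient by coefficient,
\begin{equation}\label{mean}
\int_T\omega_t(a)\,\gamma(s,\pi_t\times\sigma,\psi)\,d\mu(t)=0 .
\end{equation}

\medskip
\noindent{\sc Vanishing of the orbital integral.} Let $n\geq m$, and apply \eqref{fe} to $W_t^{[n]}$. By \eqref{howe}, the integral on the right is independent of $t$ and $s$. Multiply by $\omega_t(a)$ and integrate over $T$. By \eqref{mean}, the left side of \eqref{fe} vanishes for the function $g\mapsto\phi^{[n]}(ag)$, for all $\sigma$ and $W'$. Therefore, for $w=w(a,h)$,
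\begin{equation}\label{van}
\int_{Y_i}\phi^{[n]}(wy)\,dy=0\qquad(n\geq m).
\end{equation}
Let $w$ be relevant. We have $U_w\cap Y_i=1$. The function $\beta(u)=\psi(u)^{-1}\int_{Y_i}\phi(wyu)\,dy$ has compact support on $U_wY_i\backslash U$, and its integral is $O_w(\phi)$. For large $n$ this support lies in the image of $J_n^+$. Then $O_w(\phi)$ is a multiple of $\int_{J_n^+}\beta$, which is zero by \eqref{van}.
\end{proof}

\subsection{Case $\chi<0$}

\begin{prop}\label{hyp}
A ramification datum with $\chi<0$ is realized.
\end{prop}

\begin{proof}
{\sc Reduction to a finite field.} For $x\in S$, pull back a Katz--Gabber cover for $L_x$ by a function with a simple pole at $x$, and form its quotient stack over a small neighbourhood of $x$. These stacks glue with $X-S$ to a Deligne--Mumford orbicurve. The datum is realized if and only if this stack has a finite \'etale Galois cover by a scheme.

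Spread out the stack and its charts over a finitely generated subring of $k$, so that it is smooth and proper, with $g$, $e_x$ and $d_x$ constant. A cover of a geometric closed fibre extends over the completed strict henselization, by \cite{Ol}. By properness, the stabilizers of the extension are trivial if those of its closed fibre are. This gives a cover of the required kind over an algebraically closed extension of $k$, and then over $k$ by specialization.

So we may assume that $k=\overline\F_p$. Choose $\F_Q$ over which $X$, the points of $S$ and the totally ramified Galois extensions $L_x/K_x$ are defined. Let $F$ be the function field over $\F_Q$, and $\mathbf A$ its ring of ad\`eles. Let $N$ be a common multiple of the $2e_x$, and let $G=\GL_N$.

\medskip
\noindent{\sc A Poincar\'e series.} Choose a differential form whose divisor $\sum\nu_xx$ is disjoint from $S$, and let $\psi$ be the associated character of $\mathbf A/F$. For $x\in S$, let $\phi_x$ and $z_x$ be as in Proposition \ref{local}. For $x\notin S$, let $\mathcal K_x$ be the conjugate of $G(\OO_x)$ consisting of the matrices with unit determinant and $v_x(g_{ab})\geq(a-b)\nu_x$. Let $\phi_x$ be the Whittaker function supported on $U(F_x)\mathcal K_x$ and equal to $1$ on $\mathcal K_x$. Put $\phi=\prod_x\phi_x$ and
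$$P(g)=\sum_{\gamma\in U(F)\backslash G(F)}\phi(\gamma g).$$
This is a smooth function with compact support on $G(F)\backslash G(\mathbf A)$. Unfolding along the Bruhat decomposition gives
\begin{equation}\label{kuz}
\int_{U(F)\backslash U(\mathbf A)}P(u)\psi(u)^{-1}\,du=\sum_w\prod_xO_w(\phi_x),
\end{equation}
where $w$ runs through the relevant matrices of $G(F)$.

Suppose that $w=w(a,h)$, with $h\in\GL_i(F)$, gives a non-zero term. For $x\notin S$, we then have $w\in U(F_x)\mathcal K_xU(F_x)$. The lower left minor of size $i$ is invariant under $U$ on both sides, and has valuation at least $i(N-i)\nu_x$ on $\mathcal K_x$. As $\det w$ is a unit at $x$, we get $-v_x(a)\geq i\nu_x$. For $x\in S$, Proposition \ref{local} gives $-v_x(a)\geq id_x/e_x$. By the product formula,
$$0\geq i\Bigl(2g-2+\sum_x\frac{d_x}{e_x}\Bigr)=-i\chi ,$$
which is false. So only scalar matrices contribute to \eqref{kuz}. The constant ones contribute $1$ and the others $0$. Hence $P\neq0$.

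\medskip
\noindent{\sc Construction of the cover.} We have $P=\prod_{x\in S}z_x\cdot P'$, where $P'$ is square integrable and fixed by the $\mathcal K_x$. The spectral decomposition of $L^2(G(F)\backslash G(\mathbf A))$ (\cite{MW}) therefore provides an irreducible automorphic representation, unramified outside $S$, on which no $z_x$ vanishes. It is a constituent of a representation induced from cuspidal automorphic representations of general linear groups (\cite{Lg}), and these are also unramified outside $S$.

Fix $\overline{\mathbf Q}_\ell\simeq\mathbf C$, with $\ell\neq p$. Lafforgue attaches to each of these cuspidal representations an $\ell$-adic representation of the Weil group of $X-S$, compatible with the local correspondence at every place (\cite{La}, VI.9 and VII.5). Let $\rho$ be their direct sum.

At $x\in S$, the semisimplification of the Weil--Deligne representation of $\rho$ is some $\rho_t$ with $z_x(t)\neq0$. This inequality says that there is no non-zero morphism from $\rho_t$ to its Tate twist. So the monodromy operator vanishes, and inertia at $x$ acts by a multiple of the regular representation of $\Gamma_x$.

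The image under $\rho$ of the geometric fundamental group of $X-S$ is profinite. Any finite quotient of it in which the finitely many groups $\Gamma_x$ inject defines a cover which realizes the datum.
\end{proof}

With Proposition \ref{flat}, this completes the proof of Theorem \ref{thet}, and so of Theorem \ref{main}.

\section{Consequences, remarks and questions}

\begin{cor}
When the datum of $\X$ is realized by $\PP^1$, let $\Gamma\subset\mathrm{PGL}_2(k)$ be the group of the cover. The possibilities are then as follows.
\begin{center}
\begin{tabular}{|l|l|}
\hline
Ramification datum of $\X$ & $\X$ uniformizable\\
\hline
$\chi\leq0$ & always\\
$\chi>0$, realized, $\Gamma$ fixes no point of $\PP^1$ & always\\
$\chi>0$, realized, $\Gamma$ fixes a point of $\PP^1$ & if and only if $\delta(\Y)\neq1$\\
$\chi>0$, not realized & never\\
\hline
\end{tabular}
\end{center}
In the third case, $\X$ is uniformizable whenever no $G_x$ contains $\mu_p$.
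\end{cor}

\begin{proof}
The divisor $\Delta$ of $\Y$ is stable under $\Gamma$. If it has degree one, then $\Gamma$ has a fixed point, and some stabilizer contains $\mu_p$ by Proposition \ref{tear}.
\end{proof}

\begin{cor}
Let $\X$ be a smooth connected algebraic stack of finite type and dimension one over $k$, with finite diagonal and a dense open subscheme. If $\X$ is not proper, it is the quotient of a curve by a finite group scheme.
\end{cor}

\begin{proof}
Compactify $\X$ to an orbicurve, using at one of the missing points an Artin--Schreier chart whose conductor is so large that $\chi<0$.
\end{proof}

\begin{rem}\label{remex}
The group $G$ may have to be larger than the stabilizers, even locally. Suppose that $\X_n$ has a representable morphism to $B\alpha_p$ near $\infty$. The torsor is trivial on $C$, so it is given by a cocycle $1\otimes u-u\otimes1$ with $u\in k(C)$. Representability means that this element generates $\LL_1$, that is, $du$ has a pole of order exactly $n$. This is impossible when $n\equiv1\bmod p$.
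\end{rem}

\begin{rem}
Behrend and Noohi \cite{BN} treat the uniformization of Deligne--Mumford curves over $\mathbf C$. In characteristic $p$, Kumar and Parameswaran \cite{KP} study ramification data under the name of formal orbifolds, and realize some of them. Kobin \cite{Ko} describes the stacky curves with stabilizers $\mathbf Z/p$. We know of no published proof of Theorem \ref{thet} in general, which is why \S4 is included.

Uniformization by finite group schemes was studied by Biswas and Borne \cite{BB}, who express it as a property of the Nori fundamental gerbe. Theorem \ref{main} decides this property for all orbicurves. For actions of finite group schemes on curves, and the singularities they force, see Brion \cite{Br}.
\end{rem}

\begin{rem}
Lemma \ref{stab} is modelled on the proofs of stability of Frobenius direct images by Lange--Pauly \cite{LP} and Sun \cite{Su}. The property of $\Sigma$ used there is the classical $p$-adic criterion for order sequences (see \cite{SV}). The passage from semistability to a tensor product without cohomology is an idea of Faltings \cite{Fa}, and its treatment by Kronecker modules is due to \'Alvarez-C\'onsul and King \cite{AK}.

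Poincar\'e series have been used to globalize local representations by Henniart, Vign\'eras, and Gan--Lomel\'{\i} (see \cite{GL}), who allow auxiliary ramification. Proposition \ref{local}(iii) is what avoids it here. For $\GL_2$, related restrictions on the moduli of Kloosterman sums occur in work of Hu \cite{Hu}.
\end{rem}

\begin{rem}
The proofs give no useful bound on the order of $G$, and do not tell when the curve $Z$ can be chosen reduced. We have also left aside stacks with non-trivial generic stabilizer. It is natural to ask whether, for such stacks, $\chi\leq0$ remains sufficient once the definition of $\chi$ is adapted.
\end{rem}

\end{document}
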